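# The sharp threshold for intervals in pinned distance sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge2$. We prove that every Borel set $E\subset\mathbb R^d$ of Hausdorff dimension greater than $(d+1)/2$ has a point whose distances to $E$ contain an interval. The threshold is best possible, which disproves the expected threshold $d/2$. We also obtain the sharp bound $d+1-\dim E$ for the dimension of the exceptional pins.

## 1. Introduction

Write $\dim$ for Hausdorff dimension. For $E\subset\mathbb R^d$ and $v\in\mathbb R^d$, put
$$\Delta_v(E)=\{|v-y|:y\in E\},\qquad \mathcal B(E)=\{v\in\mathbb R^d:\Delta_v(E)\text{ has empty interior}\}.$$

Mattila and Sjölin [MS] proved that the full distance set of $E$ contains an interval when $\dim E>(d+1)/2$. Pramanik and Senthil Raani [PR] located such intervals when $\dim E$ is close to $d$. Falconer's conjecture, that $\dim E>d/2$ gives a distance set of positive length, was proved by OpenAI in 2026; see [BIY].

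We study intervals of distances from a single point of $E$. Peres and Schlag [PS] obtained these when $\dim E>(d+2)/2$. The best previous thresholds, as surveyed in [GPPP], are:

- $7/4$ for $d=2$ and $12/5$ for $d=3$, by Borges, Foster, Ou and Palsson [BFOP];
- $\frac d2+\frac34+\frac3{4(2d-1)}$ for $d\ge4$, by Borges, Ou and Pasquariello.

According to [BFOP], the true threshold was widely believed to be $d/2$. We show that it is $(d+1)/2$ in every dimension.

**Theorem 1.** *Let $d\ge2$, and let $E\subset\mathbb R^d$ be Borel with $\dim E>(d+1)/2$. Then*
$$\dim\mathcal B(E)\le d+1-\dim E.$$
*In particular, $\Delta_v(E)$ contains an interval for some $v\in E$.*

**Theorem 2.** *Let $d\ge2$.*

*(a) There is a compact $E\subset\mathbb R^d$ with $\dim E=(d+1)/2$ such that $\Delta_v(E)$ has empty interior for every $v\in E$.*

*(b) For each $s\in((d+1)/2,d]$ there is a compact $E$ with $\dim E=s$ and $\dim\mathcal B(E)=d+1-s$.*

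We do not determine the unpinned threshold for intervals, or the location of the intervals as asked in [PR].

**Method.** Too many exceptional pins give a large family of spheres missing $E$. We couple these spheres to $\delta$-close points of $E$, and show that such a coupling can always be refined to scale $\delta^{1+\varepsilon}$. Iteration gives a contradiction. The main work is to find a range of scales at which refinement is possible.

The one deep input is the planar Furstenberg theorem of Ren and Wang [RW]. We borrow limiting branching functions on phase space, and the use of the high–low method [GSW] for lower bounds, from Cohen, Pohoata and Zakharov [CPZ]. The descent on intervals of scales in Section 4 is in the spirit of [KS], of Huang's bootstrapping [Hu], and of the proof of Falconer's conjecture. Related planar incidence bounds are studied in [FLO] and [CF]; we do not use them.

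**Notation.** Put $n=d-1$ and write $y=(x,y_d)$ with $x\in\mathbb R^n$. For a vector in Section 2 or a centre in Section 3, a prime denotes the first $n$ coordinates. A measure is $s$-Frostman if balls of radius $r$ have mass $\lesssim r^s$. Monotonicity is meant in the weak sense, and $u_\pm=\max(\pm u,0)$.

## 2. The examples

We transplant a parabolic lattice (compare [IS]) to spheres by inversion. For $o\in\mathbb R^d$ define
$$\phi(v)=\frac{(-(v-o)',\,1/2)}{v_d-o_d},\qquad \psi(y)=\frac{y-o}{|y-o|^2}.$$
Then $|v-y|=|v-o|$ if and only if $\psi_d=\phi_d+\phi'\cdot\psi'$.

Consider the countably many triples $(U,V,o)$ in which $U,V$ are rational open balls with disjoint closures, $o\in\mathbb Q^d\setminus\overline V$, and $v_d\ne o_d$ on $\overline U$. The maps $\phi,\psi$ are diffeomorphisms near $\overline U,\overline V$ respectively. For positive integers $q_1,q_2$ and $Q=q_1q_2$, let
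$$\Gamma_1=q_1^{-1}\mathbb Z^n\times Q^{-1}\mathbb Z,\qquad \Gamma_2=q_2^{-1}\mathbb Z^n\times Q^{-1}(\mathbb Z+\tfrac12).$$
Let $h_e$ be the indicator of the closed $c/Q$-neighbourhood of $\Gamma_e$, normalized to have mean one. For small $c=c(U,V,o)$,
$$v\in U,\quad y\in V,\quad h_1(\phi(v))\,h_2(\psi(y))>0\quad\Longrightarrow\quad |v-y|\ne|v-o|. \tag{2.1}$$

Fix $\beta_1,\beta_2\ge0$ with sum $1$, and let $q_1,q_2\to\infty$ with $\log q_e/\log Q\to\beta_e$. Then $h_e\to1$ weakly. Its integral over a ball of radius $r\le1$ is bounded by a constant times
$$r^d\quad(r\ge q_e^{-1}),\qquad rq_e^{-n}\quad(Q^{-1}\le r\le q_e^{-1}),\qquad r^d(Q/q_e)^n\quad(r\le Q^{-1}).$$
This is uniformly $O(r^\sigma)$ for each $\sigma<1+n\beta_e$.

Take a bounded, a.e. continuous density on $[0,1]^d$, and multiply it by $h_1\circ\phi$ on $U$, or by $h_2\circ\psi$ on $V$, or both. Its mass changes by $o(1)$. So does its $\sigma$-energy $\iint|y-\tilde y|^{-\sigma}$, for $\sigma$ below the relevant exponents $1+n\beta_e$. Indeed, weak convergence handles the part away from the diagonal, and the ball bound with a slightly larger exponent handles the rest.

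Start with density one and perform this operation for each triple in turn.

- For (a), apply both multiplications to one density, with $\beta_1=\beta_2=1/2$.
- For (b), apply them to two separate densities, with $1+n\beta_2=s$.

At step $N$, choose $q_1,q_2$ so large that the masses change by less than $2^{-N-2}$. Require the same of the energies for the first $N$ exponents in a sequence increasing to $1+n\beta_e$.

Weak limits are nonzero and have all these energies finite. Their supports $X,E$ satisfy $\dim X\ge1+n\beta_1$ and $\dim E\ge1+n\beta_2$, with $X=E$ in case (a).

Fix $v\in X$ and a rational ball $V$ with $v\notin\overline V$. By (2.1), $\Delta_v(E\cap V)$ omits $|v-o|$ for every rational $o\notin\overline V$ with $o_d\ne v_d$. These numbers are dense in $(0,\infty)$, so the $\sigma$-compact set $\Delta_v(E\cap V)$ is meagre. Countably many such $V$ cover $E\setminus\{v\}$. Thus $X\subset\mathcal B(E)$ by Baire's theorem.

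Theorem 1 now forces the equalities of dimensions stated in Theorem 2. ∎

## 3. Branching functions

### 3.1. Cells

Let $\mathcal S$ be the set of spheres with centre $v\in[0,1]^d-(0,\dots,0,100d)$ and radius $\rho\in[50d,200d]$. Over $[0,1]^n$, the upper hemisphere of $p\in\mathcal S$ is a graph, also denoted $p(x)$. Put
$$a(p)=1/\rho,\qquad N_p(x)=(x-v')/\rho.$$
Then $\nabla p=-N_p/\sqrt{1-|N_p|^2}$. For each $x$, the triple $(a(p),N_p(x),p(x))$ gives bi-Lipschitz coordinates on $\mathcal S$.

A *scale* is a vector $w=(\mathbf i;k,\mathbf l,j)\in[0,1]^{2n+2}$ with $k\le l_m\le j$ for $1\le m\le n$. We use two convex polytopes of scales:
$$\begin{aligned}
\mathcal D_1&=\{l_m\le k+i_m\ \text{for all }m,\quad j\le\min\mathbf l+\min\mathbf i\},\\
\mathcal D_2&=\{j\le l_m+i_m\ \text{for all }m,\quad \max\mathbf l\le k+\min\mathbf i\}.
\end{aligned}$$
Both are closed under the coordinatewise maximum $\vee$. Put $S_p=N_p$ for $\mathcal D_1$ and $S_p=\nabla p$ for $\mathcal D_2$.

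Let $R$ be large, and round all lengths to powers of two. The *$w$-cell* of a pair $(p,x)$ records:

- the dyadic box with sides $R^{-i_m}$ containing $x$, whose lowest corner we call $x_0$;
- the dyadic intervals of lengths $R^{-k}$, $R^{-l_m}$, $R^{-j}$ containing $a(p)$, $S_p(x_0)_m$, $p(x_0)$ respectively.

The domains are chosen so that the bounds
$$|a(p)-a(q)|\lesssim R^{-k},\qquad |(S_p-S_q)_m|\lesssim R^{-l_m},\qquad |p-q|\lesssim R^{-j} \tag{3.1}$$
hold throughout the box once they hold at one point of it. For $\mathcal D_1$, use $N_p(x)=N_p(x_0)+a(p)(x-x_0)$ and integrate the gradient. For $\mathcal D_2$, use that the Hessian of $p-q$ is $O(R^{-k})$.

Consequently, if $w\le\tilde w$, the $\tilde w$-cell determines the $w$-cell up to $O(1)$ choices. For arbitrary $w,\tilde w$, the two cells together determine the $(w\vee\tilde w)$-cell up to $O(1)$ choices.

Fix a cell, a sphere $q$ in it, and an index $m$. We have bounded local coordinates
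$$\xi=R^{i_m}(x-x_0)_m,\quad A=R^k(a(p)-a(q)),\quad B=R^{l_m}(S_p-S_q)_m(x_0),\quad \Gamma=R^j(p-q)(x_0).$$
In $\mathcal D_1$, if $l_m=k+i_m$, then
$$R^{l_m}(N_p-N_q)_m(x)=B+A\xi. \tag{3.2}$$
In $\mathcal D_2$, suppose $j=l_m+i_m$. If $k+2\min\mathbf i$ and all the other sums $l_{m'}+i_{m'}$ are at least $j+r$, Taylor's formula gives
$$R^j(p-q)(x)=\Gamma+B\xi+O(R^{-r}). \tag{3.3}$$

### 3.2. Passing to a limit

Suppose we have a probability measure and $T$ partitions, each with $R^{O(1)}$ parts. We can restrict to a set of mass $(\log R)^{-O(T)}$ on which the non-null parts of each partition have equal masses, up to a factor $(\log R)^{O(T)}$.

To do so, discard parts of negligible polynomial size and pigeonhole the $T$ masses dyadically, retaining mass $\theta$. Then repeatedly delete any part retaining less than a fraction $\theta/(2T)$ of its original mass. These deletions cost at most $\theta/2$. We call this *uniformization*.

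Given measures on pairs $(p,x)$ with $R\to\infty$, uniformize over slowly increasing finite sets of rational scales and normalize. Along a subsequence, every non-null $w$-cell has mass
$$R^{-H_e(w)+o(1)}\qquad(w\in\mathcal D_e\text{ rational}).$$
Counting subcells gives $0\le H_e(\tilde w)-H_e(w)\le\|\tilde w-w\|_1$ for $w\le\tilde w$. So $H_e$ extends to a Lipschitz function. Submodularity of Shannon entropy gives
$$H_e(w\vee\tilde w)+H_e(w\wedge\tilde w)\le H_e(w)+H_e(\tilde w) \tag{3.4}$$
whenever these points are in $\mathcal D_e$. Thus *an increment in one variable decreases when the other variables increase*.

Call a scale *isotropic* if all $i_m=i$ and all $l_m=l$. On these scales $H_1=H_2$, giving a function $H(i;k,l,j)$ on
$$\mathcal D=\{(i;k,l,j)\in[0,1]^4:0\le l-k\le i,\ 0\le j-l\le i\}.$$
Let $F_1$ and $F_2$ be its faces $l=k+i$ and $j=l+i$. Write
$$I=\partial_iH,\qquad K=\partial_kH,\qquad L=\partial_lH,\qquad J=\partial_jH.$$
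Thus $I,L\in[0,n]$ and $K,J\in[0,1]$.

A point of $F_1\cup F_2$ is *regular* if it lies on no other face and $H$ is differentiable there relative to $\mathcal D$.

**Lemma 3.** *Almost every point of each of $F_1$, $F_2$ and $F_1\cap F_2$ is regular.*

*Proof.* Let $u$ be the coordinate $i$. On $F_1\cap F_2$, also allow $u=k$. At fixed $u$, the set in question is a union of parallel segments along which all three remaining coordinates strictly increase. The directions are $(k,l,j)=(1,1,1)$ and $(i,l,j)=(1,1,2)$ respectively.

For a.e. $u$, the derivative $\partial_uH(u,z)$ exists for all interior $z$ in a fixed countable dense set. It decreases in $z$. At a point $z_0$ of one of the segments, take its limits from strictly below and strictly above $z_0$. The open intervals between these limits are disjoint for distinct $z_0$ on the segment. Hence the limits agree, with countably many exceptions.

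Where they agree, (3.4) squeezes all $u$-increments within distance $r$ of $(u,z_0)$ to a fixed linear function, with error $o(r)$.

The restriction of $H$ to the set in question is a.e. differentiable by Rademacher's theorem. Any nearby point of $\mathcal D$ is reached from $F_e$ by a move in $i$. It is reached from $F_1\cap F_2$ by a move in $i$ followed by one in $k$. These moves stay in $\mathcal D$, which proves the lemma. ∎

### 3.3. Local inequalities

We use [RW, Theorem 4.1] in the following form, obtained from its formulation for sets by dyadic pigeonholing.

**Theorem (Ren–Wang).** *Let $0<\sigma\le1$, $0<t\le2$ and $\varepsilon>0$. There is $\eta>0$ such that the following holds for small $\Delta$. Let $(P,\xi)$ be a bounded random element of $\mathbb R^2\times\mathbb R$. For $\Delta\le r\le1$, suppose that $P$ lies in any $r$-ball with probability at most $\Delta^{-\eta}r^t$. Suppose also that, given the $\Delta$-square containing $P$, the variable $\xi$ lies in any $r$-interval with probability at most $\Delta^{-\eta}r^\sigma$. Then the resulting lines through $P$ with slope $\xi$ have $\Delta$-covering number at least*
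$$\Delta^{-\sigma-\min\{t,(\sigma+t)/2,1\}+\varepsilon}.$$

**Lemma 4.** *At regular points,*
$$K>0\ \Longrightarrow\ L\ge\min(I+K,\lceil I\rceil)\qquad\text{on }F_1, \tag{3.5}$$
$$J<1\ \Longrightarrow\ n-L\ge\min(I+1-J,\lceil I\rceil)\qquad\text{on }F_2. \tag{3.6}$$

*Proof.* Fix a regular point $w_0\in F_e$. The tangent cone of $\mathcal D_e$ at $w_0$ is stable under increasing $\mathbf i$ and under translation along $\mathbf v=(\mathbf0;1,\mathbf1,1)$. On this cone take locally uniform subsequential limits
$$\widetilde H(w)=\lim_{r\to0}\frac{H_e(w_0+rw)-H_e(w_0)}r,\qquad
\widehat H(w)=\lim_{T\to\infty}\big(\widetilde H(w+T\mathbf v)-\widetilde H(T\mathbf v)\big).$$
On isotropic points, $\widehat H=Ii+Kk+Ll+Jj$.

By (3.4), an $i_m$-increment of $\widetilde H$ has a limit as all of $k,\mathbf l,j$ tend to $+\infty$. The corresponding increment of $\widehat H$ is therefore independent of $(k,\mathbf l,j)$.

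So $\widehat H$ is a function of $\mathbf i$ plus a submodular function of $(k,\mathbf l,j)$, each defined on the whole space. The $k$- and $j$-increments of the second function are squeezed between those at isotropic points. It follows that
$$\widehat H=h_1(\mathbf i)+Kk+h_2(\mathbf l)+Jj,\qquad h_1(t\mathbf1)=It,\quad h_2(t\mathbf1)=Lt.$$

The Lipschitz functions $h_1,h_2$ have asymptotic slopes $I,L$ on every line parallel to $\mathbf1$. Given $\varepsilon>0$, Fubini's theorem therefore supplies differentiability points $\mathbf i,\mathbf l$ whose partial derivatives $I_m,L_m\in[0,1]$ satisfy $\sum I_m\ge I-\varepsilon$ and

- $\mathbf l=\mathbf i+k\mathbf1$ for some $k$, with $\sum L_m\le L+\varepsilon$, if $e=1$;
- $\mathbf l=j\mathbf1-\mathbf i$ for some $j$, with $\sum L_m\ge L-\varepsilon$, if $e=2$.

Take $j$ very negative in the first case and $k$ very large in the second.

Fix $m$ and undo the limits, slightly increasing the coordinates $i_{m'}$ with $m'\ne m$. For every $\eta>0$ we obtain rational $w\in\mathcal D_e$ and $r>0$ with these properties:

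- The $m$-th coordinatewise constraint is an equality, and all other constraints have slack at least $3r$.
- On $\mathcal D_e\cap(w+[0,r]^{2n+2})$, the function $H_e$ is within $\eta r$ of an affine function with the slopes just found.

Condition on one $w$-cell and put $\Delta=R^{-r}$.

Suppose $e=1$ and $K,I_m>0$. Apply Ren–Wang to the points $(A,B)$ and the lines $B+A\xi=\text{const}$. Squares of points correspond to increasing $k,l_m$ equally, so the points have exponent $K+L_m$. Increasing $i_m$ in addition shows that the conditional directions have exponent $I_m$. By (3.2), lines correspond to increasing $i_m,l_m$ equally, so they have exponent $I_m+L_m$. Letting $\eta\to0$ gives
$$L_m\ge\min\{K+L_m,\ (I_m+K+L_m)/2,\ 1\}.$$
Hence $L_m\ge\min(I_m+K,1)$.

In particular $L_m\ge I_m$ for all $m$. Either one index has $L_m\ge I_m+K$, or $L_m=1$ whenever $I_m>0$. Summing and letting $\varepsilon\to0$ proves (3.5), since the ceiling function is increasing and left-continuous.

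For $e=2$, use the points $(B,\Gamma)$ and (3.3). The exponents of the points, directions and lines are $L_m+J$, $I_m$ and $I_m+J$. If $J<1$ and $I_m,L_m>0$, we obtain $I_m+L_m\le J$.

If such an index exists, then $\sum(I_m+L_m)\le n-1+J$. Otherwise $\sum L_m\le n-\lceil\sum I_m\rceil$. This proves (3.6). ∎

## 4. Two lower bounds for the branching function

Define
$$g(j)=(1+\tfrac n2)j-H(0;j,j,j),\qquad G(k,j)=\max_{[k,j]}g,$$
$$D(i,j)=H(i;j,j,j)-H(0;j,j,j).$$
The function $D$ measures the spread of the points along a sphere. It decreases in $j$. Parametrize $F_1\cap F_2$ by
$$c(k,j)=\Big(\frac{j-k}2;\,k,\frac{j+k}2,j\Big),\qquad 0\le k\le j\le1.$$

**Proposition 5.** *Suppose that $D(i,1)\ge(n/2+\tau)i$ for all $i$, where $\tau>0$.*

*(a) For a.e. $(k,j)$ with $K(c(k,j))>0$,*
$$H(c(k,j))\ge2D\big(\tfrac{j-k}2,j\big)+j+\tfrac n2k-G(k,j).$$

*(b) Everywhere on $F_2$,*
$$H(i;k,l,j)\ge D(i,j)+j+\tfrac n2l-G(k,j).$$

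We justify comparisons of derivatives by smoothing. Let $\varphi$ be a smooth probability density supported in the interior of $\mathcal D$, and put
$$H^\varepsilon(w)=\int H((1-\varepsilon)w+\varepsilon z)\varphi(z)\,dz.$$
The mixed second derivatives of $H^\varepsilon$ are nonpositive. Also $H^\varepsilon\to H$ uniformly, and the gradients converge boundedly at regular points. Comparisons using only (3.4) can therefore be made for $H^\varepsilon$, integrated, and passed to the limit.

We often use $\partial_iD(i,j)\le I(i;k,l,j)$, which follows from (3.4).

### Step 1. An auxiliary function

For $0\le i\le j-k$, let
$$z_k(i,j)=(i;\max(k,j-2i),j-i,j)\in F_2.$$
For a.e. $k$, almost all these points are regular. Put
$$\overline D_k(i,j)=\int_0^iI(z_k(r,j))\,dr,\qquad
M_k(i,j)=1-\operatorname*{ess\,sup}_{0<r<i}J(z_k(r,j)).$$
In the sense of distributions,
$$\partial_j\overline D_k\le J\circ z_k-1+M_k\le0. \tag{4.1}$$
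Indeed, for smooth $H$ the chain rule gives
$$\partial_j(I\circ z_k)\le H_{ij}\circ z_k\le\min\{0,\partial_i(J\circ z_k)\}.$$
Integrating yields $\partial_j\overline D_k\le J(z_k(i,j))-J(z_k(r,j))$ for every $r<i$. Take the infimum over $r$ and pass to the limit, using lower semicontinuity of the essential supremum.

Choose a version of $\overline D_k$ that is Lipschitz in $i$ and decreasing in $j$. It is continuous outside countably many lines $j=\text{const}$, and (4.1) can be integrated along almost every line on which $j$ increases. Where $2i\le j-k$, the definitions do not depend on $k$.

On the triangle $0\le k\le j\le1$, write $t=(j-k)/2$. Set $M(k,j)=M_k(t,j)$ and evaluate $I,K,L,J$ at $c(k,j)$ unless indicated otherwise. Define
$$\Lambda(k,j)=D(t,j)+\overline D_k(t,j)-H(c(k,j))+j+\tfrac n2k.$$
Then $\Lambda(j,j)=g(j)$. With $u=L-I$ and $u^*=n-I-L$, differentiation and (4.1) give
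$$-\partial_k\Lambda\le K-\tfrac12u^*,\qquad \partial_j\Lambda\le M-\tfrac12u. \tag{4.2}$$

Let $\Omega_K=\{K>0\}$ and $\Omega_M=\{M>0\}$. The function $K$ decreases in $j$, and $M$ increases in $k$. So $\Omega_K$ is stable under decreasing $j$, and $\Omega_M$ is stable under increasing $k$. Since $M\le1-J$, Lemma 4 gives
$$u\ge\min(K,\lceil I\rceil-I)\ \text{ on }\Omega_K,\qquad
u^*\ge\min(M,\lceil I\rceil-I)\ \text{ on }\Omega_M. \tag{4.3}$$

We remove null sets from $\Omega_K$ and $\Omega_M$ so that our a.e. statements hold at each remaining point, and almost everywhere on both coordinate lines through it. Countably many applications of Fubini's theorem achieve this.

### Step 2. Comparison with $g$

Let $\gamma_n=1$ for even $n$ and $\gamma_n=1/2$ for odd $n$. Put $f(r)=r+\min(r,\gamma_n)$. We claim that a.e.
$$f(K(k,j))\le g'(k)_-,\qquad f(M(k,j))\le g'(j)_+. \tag{4.4}$$

By hypothesis, $\partial_iD(t,1)>n/2$ on a set of positive measure in every neighbourhood of zero. For a generic such $t$, we have $I>n/2$ a.e. on the line $j-k=2t$. Thus $\lceil I\rceil\ge n/2+\gamma_n$ there. Put
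$$g_t(j)=(1+\tfrac n2)j-H(c(j-2t,j)),\qquad g_t'=1+\tfrac n2-K-L-J.$$

On this line, $K>0$ forces $L>n/2$, while $J<1$ forces $L<n/2$. These cases are therefore exclusive. Lemma 4 now gives
$$K>0\Rightarrow -g_t'\ge f(K),\qquad J<1\Rightarrow g_t'\ge f(1-J).$$
For $j-k>2t$, monotonicity of $K$ and the definition of $M$ imply
$$-g_t'(k+2t)\ge f(K(k,j))\ \text{ on }\Omega_K,\qquad g_t'(j)\ge f(M(k,j))\ \text{ on }\Omega_M.$$
As $t\to0$, the bounded functions $g_t'$ and their translates by $2t$ converge weakly to $g'$. This proves (4.4).

### Step 3. The envelope

Let $W(k,j)$ be the supremum of $\Lambda(k',j')$ over points with $[k',j']\subset[k,j]$ that lie in $\Omega_K$, in $\Omega_M$, or on the diagonal. Clearly $W\ge G$. Our goal is to prove $W=G$.

For $k\le\kappa\le j$, (4.2) and (4.3) give
$$\begin{aligned}
\Lambda(k,j)&\le W(\kappa,j)+\int_k^\kappa K(r,j)\,dr&&\text{on }\Omega_M,\\
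\Lambda(k,j)&\le W(k,\kappa)+\int_\kappa^jM(k,r)\,dr&&\text{on }\Omega_K.
\end{aligned} \tag{4.5}$$

From a point of $\Omega_K$, decrease $j$ until reaching $\Omega_M$ or the diagonal. By (4.2), this loses an arbitrarily small amount of $\Lambda$. Likewise, from $\Omega_M$ we can increase $k$ until reaching $\Omega_K$ or the diagonal. Hence *either one of the two sets, together with the diagonal, suffices to compute $W$*.

Apply (4.4) and (4.5) to nearly maximizing points. If a point reaches the diagonal, continue along it, where $\Lambda=g$. We obtain
$$W(k,j)-W(\kappa,j)\le\int_k^\kappa g'_-,\qquad W(k,j)-W(k,\kappa)\le\int_\kappa^jg'_+. \tag{4.6}$$
In particular, $W$ is Lipschitz.

### Step 4. Moving both endpoints

We claim that the two costs in (4.6) need not be added. For $k\le k'\le j'\le j$,
$$W(k,j)-W(k',j')\le\max\Big(\int_k^{k'}g'_-,\ \int_{j'}^jg'_+\Big). \tag{4.7}$$

Put $W_1=-\partial_kW$ and $W_2=\partial_jW$, and consider a generic point where both are positive. Then $W$ is strictly smaller on every proper subinterval. Nearly maximizing points must therefore converge to $(k,j)$, and $W=\Lambda$ there.

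Apply (4.5) to these points and differentiate in $\kappa$. This gives $W_1\le K(k,j_0)$ and $W_2\le M(k_0,j)$ for all $j_0,k_0\in(k,j)$ in a fixed generic countable dense set. Monotone functions are a.e. continuous, so $K,M>0$ at almost every such point.

The partial derivatives of $W$ and $\Lambda$ agree a.e. where the functions agree. Therefore (4.2) gives
$$W_1\le K-\tfrac12u^*,\qquad W_2\le M-\tfrac12u,\qquad u,u^*\ge0.$$
We deduce that
$$\frac{W_1}{f(K)}+\frac{W_2}{f(M)}\le1. \tag{4.8}$$

For even $n$ this is immediate, since $f(r)=2r$.

For odd $n$, note that $u+u^*=n-2I\ge0$. Either $I\le(n-1)/2$, in which case $u+u^*\ge1$, or $\lceil I\rceil-I\ge1/2$. Using (4.3) in the second case, we always have
$$u+u^*\ge\min(K,\tfrac12)+\min(M,\tfrac12).$$
Now (4.8) follows from $f\le3/2$ and the elementary inequality
$$\frac r{f(r)}-\frac13\min(r,\tfrac12)\le\frac12\qquad(0<r\le1).$$

To prove (4.7), we may assume by (4.6) that both endpoints move. Choose $\sigma_1\ge g'_-$ on $[k,k']$ and $\sigma_2\ge g'_+$ on $[j',j]$, bounded above and away from zero. Arrange that their integrals are equal and arbitrarily close to the maximum in (4.7).

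By (4.4), (4.6) and (4.8), $W_1/\sigma_1+W_2/\sigma_2\le1$ a.e. Use the primitives of $\sigma_1,\sigma_2$ as coordinates and integrate along the diagonal of the resulting square. An a.e. directional derivative bound for a Lipschitz function holds, after integration, on every segment in that direction. This proves (4.7).

### Step 5. The face $F_2$

We claim that on $F_2$,
$$j+\tfrac n2l+D(i,j)-H(i;k,l,j)\le\max_{l\le j'\le j}\big(W(k,j')-\tau(j'-l)\big). \tag{4.9}$$
By continuity, it suffices to treat generic $k,l,j$. The left side is at most
$$Y(j):=j+\tfrac n2l+\overline D_k(j-l,j)-H(z_k(j-l,j)).$$
We have $Y(l)=g(l)\le W(k,l)$. By (4.1),
$$Y'(j)\le M_k(j-l,j)+\mathbf1_{\{j<2l-k\}}K(2l-j,j).$$
So it is enough to bound $Y(j')$ at generic $j'$ where this right side is positive.

For such $j'$, put
$$Q(r)=D(r,j')+\overline D_k(r,j')-H(z_k(r,j'))+j'+\tfrac n2(j'-2r).$$
If $j'<2l-k$, then $Q(j'-l)=\Lambda(2l-j',j')\le W(k,j')$.

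Otherwise $M_k(j'-l,j')>0$. Then $(k,j')\in\Omega_M$, and $J<1$ a.e. on the path $z_k(r,j')$, $r<j'-l$. By (3.6),
$$Q'=\partial_iD+L-n\le I+L-n\le0\qquad\text{for }\tfrac{j'-k}2<r<j'-l.$$
Hence $Q(j'-l)\le\Lambda(k,j')\le W(k,j')$.

In both cases,
$$Y(j')=Q(j'-l)-D(j'-l,j')+\tfrac n2(j'-l)\le W(k,j')-\tau(j'-l).$$
This proves (4.9).

### Step 6. Long moves

Let $\lambda\ge0$ be the least number such that $W(k,j)\le G(k,j)+\lambda(j-k)$ everywhere. It is finite by (4.6). Put $\lambda_0=(\lambda-\tau)_+$. We prove
$$\Lambda(k,j)\le W(k,\kappa)+G(\kappa,j)-g(\kappa)+\lambda_0(j-\kappa) \tag{4.10}$$
for $(k,j)\in\Omega_K$ and $\frac{k+j}2\le\kappa\le j$, and
$$\Lambda(k,j)\le W(\kappa,j)+G(k,\kappa)-g(\kappa)+\lambda_0(\kappa-k) \tag{4.11}$$
for $(k,j)\in\Omega_M$ and $k\le\kappa\le\frac{k+j}2$. We may take $\kappa$ generic.

*Proof of (4.10).* For $\kappa\le r\le j$, put
$$X(r)=H\big(\tfrac{r-k}2;\kappa,\kappa,r\big)-D\big(\tfrac{r-k}2,r\big).$$
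By (3.4), the first term has derivative at most $I/2+J$, evaluated at $c(k,r)$. There $L\ge I$. Since $\overline D_k$ decreases in its second variable, the definition of $\Lambda$ gives
$$\partial_r\Lambda(k,r)\le1-X'(r).$$
We have $X(\kappa)=(1+n/2)\kappa-g(\kappa)$. By (3.4) and (4.9),
$$X(j)\ge H(j-\kappa;\kappa,\kappa,j)-D(j-\kappa,j)\ge j+\tfrac n2\kappa-G(\kappa,j)-\lambda_0(j-\kappa).$$
Integration proves (4.10).

*Proof of (4.11).* By (4.5), it suffices to show
$$\int_k^\kappa K(\cdot,j)\le G(k,\kappa)-g(\kappa)+\lambda_0(\kappa-k).$$
We may suppose the integral is positive. Increasing $k$, with arbitrarily small loss in the integral, we may also suppose that $k$ is generic and $K(k,j)>0$.

Put $r=\kappa-k$ and consider the path
$$z(i)=\begin{cases}(i;\kappa-2i,\kappa-i,\kappa),&0\le i\le r/2,\\ (i;k,k+i,\kappa),&r/2\le i\le r.\end{cases}$$
The segment $(i;\kappa-i,\kappa,\kappa)$ has the same endpoints. Coordinatewise, it lies above $z(i)$ and below $c(\kappa-i,j)$. Differentiating along it and using (3.4) gives
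$$H(z(r))-H(z(0))\le\int_0^rI(z(i))\,di-\int_k^\kappa K(\cdot,j).$$

The second half of the path lies in $F_1$, below $c(k,j)$, with the same $k$. Thus $K>0$ and $L\ge I\ge\partial_iD$ there. Integrate along this half and use the definition of $\Lambda(k,\kappa)$ at its initial point. We get
$$H(z(r))\ge\int_0^rI(z(i))\,di+D(r,\kappa)+\kappa+\tfrac n2k-\Lambda(k,\kappa).$$
Combining the last two inequalities yields
$$\int_k^\kappa K(\cdot,j)\le\Lambda(k,\kappa)-g(\kappa)-\tau r.$$
Since $(k,\kappa)\in\Omega_K$, we have $\Lambda(k,\kappa)\le G(k,\kappa)+\lambda r$. This proves (4.11).

### Step 7. Conclusion

Fix $\lambda_1>\lambda_0$ and $\varepsilon>0$. Choose a piecewise linear $\tilde g$ with $\tilde g(0)=g(0)$ and $\int_0^1|g'-\tilde g'|<\varepsilon$. Let $(k,j)$ maximize
$$V(k,j)=W(k,j)-\max_{[k,j]}\tilde g-\lambda_1(j-k)-\int_k^j|g'-\tilde g'|.$$

Suppose $k<j$. Then $W$ is strictly smaller on every proper subinterval. Nearly maximizing points for $W(k,j)$, from either $\Omega_K$ or $\Omega_M$, converge to $(k,j)$. Thus (4.10) and (4.11) hold with $W(k,j)$ on the left.

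If $\tilde g$ attains its maximum on $[k,j]$ at an interior point $\kappa$, move the nearer endpoint to $\kappa$. On the removed interval, $\max g-g(\kappa)\le\int|g'-\tilde g'|$. So (4.10) or (4.11) shows that $V$ strictly increases.

Otherwise the maximum is attained only at endpoints. Move each maximizing endpoint inward until $\tilde g$ has dropped by the same small $\beta>0$. The maximum of $\tilde g$ drops by $\beta$. By (4.7), $W$ drops by at most $\beta$ plus the integral of $|g'-\tilde g'|$ over the removed set. Again $V$ strictly increases.

Both cases are impossible. Hence $k=j$, and $V\le\varepsilon$ everywhere. Letting $\varepsilon\to0$ and $\lambda_1\to\lambda_0$ gives $\lambda\le(\lambda-\tau)_+$. Therefore $\lambda=0$ and $W=G$.

Part (a) follows because $\overline D_k\ge D$. Part (b) follows from (4.9). ∎

## 5. Refining a coupling

We first record the planar high–low inequality in the form of [CPZ]. Fix a smooth even $\psi$ with $\mathbf1_{[-1/2,1/2]}\le\psi\le\mathbf1_{[-1,1]}$.

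**Lemma 6.** *Let $\nu,\mu$ be finite measures on a fixed bounded subset of $\mathbb R^2$. Suppose they give mass at most $m_1,m_2$ respectively to every $\omega$-square. Put*
$$\mathcal I(\omega)=\iint\omega^{-1}\psi\Big(\frac{\Gamma+B\xi-\zeta}\omega\Big)\,d\nu(B,\Gamma)\,d\mu(\xi,\zeta).$$
*Then $|\mathcal I(\omega)-\mathcal I(\omega/2)|\lesssim\omega^{-3/2}(m_1m_2\|\nu\|\|\mu\|)^{1/2}$.*

*Proof.* Let $\chi=\psi-2\psi(2\,\cdot)$ and
$$F(\xi,\zeta)=\int\omega^{-1}\chi\big((\Gamma+B\xi-\zeta)/\omega\big)\,d\nu.$$
Expand $\iint\varphi(\xi)F^2\,d\xi\,d\zeta$, where $\varphi$ is a smooth cutoff. The moments of $\chi*\chi$ of orders zero and one vanish. Hence two points $(B,\Gamma)$ at distance $r$ contribute $O(\omega^2(\omega+r)^{-3})$.

Summing over dyadic $r$ gives $O(\omega^{-1}m_1\|\nu\|)$. The same holds for the derivatives $(\omega\partial)^\beta F$. By the Sobolev inequality, the sum of $\sup F^2$ over the relevant $\omega$-squares is $O(\omega^{-3}m_1\|\nu\|)$. Apply Cauchy–Schwarz to $\int F\,d\mu$. ∎

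Fix exponents $s,b,\tau$ satisfying
$$s>\tfrac{d+1}2\ge b,\qquad 0<2\tau<b+s-d-1,\qquad \alpha:=\tfrac n2+\tau<s-1. \tag{5.1}$$
Let $\mu$ be an $s$-Frostman probability measure on $[0,1)^d$, and $\nu$ a $b$-Frostman probability measure on $\mathcal S$.

A *$(\delta,\varepsilon)$-coupling* is a probability measure $\pi$ on pairs $(p,y)$ with $|p(x)-y_d|\le\delta$, such that:

1. $\pi\le\delta^{-1-\varepsilon}\,\nu\times\mu$.
2. The $y$-marginal is at most $\delta^{-\varepsilon}\mu$.
3. For every dyadic cube $Q\subset[0,1)^n$ of side $r\ge\delta$, the $p$-marginal of $\pi|_{\{x\in Q\}}$ is at most $\delta^{-\varepsilon}r^\alpha\nu$.

**Proposition 7.** *There are $\varepsilon,\delta_0>0$, depending only on $d$, the exponents and the Frostman constants, with the following property. If a $(\delta,\varepsilon)$-coupling exists for a dyadic $\delta<\delta_0$, then a $(\delta',\varepsilon)$-coupling exists, where $\delta'$ is the largest dyadic number at most $\delta^{1+\varepsilon}$.*

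*Proof.* Suppose not. For $\varepsilon=1/N$ there are counterexamples with $R=1/\delta$ arbitrarily large. Write $\lessapprox$ for inequalities up to factors $(\log R)^{O_N(1)}$. Choose $R$ so large that the accumulated factors below are at most $R^{\varepsilon^2}$, and let $N\to\infty$.

It suffices to construct, for large $N$, a measure of mass $\gtrapprox1$ on $\delta'$-incidences that satisfies conditions 1–3 at scale $\delta'$, with $\lessapprox\delta^{-\varepsilon}$ in place of $(\delta')^{-\varepsilon}$.

**Preparation.** Divide $\mathcal S$ and $[0,1)^d$ into dyadic $\delta$-cubes $U$ and $V$. On each $U\times V$, replace $\pi$ by the multiple of $\nu\times\mu$ having the same mass. This preserves conditions 1–3, and the incidence error remains $O(\delta)$.

Pigeonhole so that the occupied cubes have $\nu(U)\sim\nu_0$ and $\mu(V)\sim\mu_0$. Assign each $U\times V$ to cells using its centre. Uniformize as in Section 3, including the partitions by $U$, by $V$ and by $U\times V$.

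Let $H$ be a resulting limit function. Write $D(i)=D(i,1)$ and $S=H(1;0,0,1)$. There are $R^{H(0;1,1,1)+o(1)}$ occupied cubes $U$ and $R^{S+o(1)}$ occupied cubes $V$. By the marginal bounds,
$$\nu_0=R^{-H(0;1,1,1)+o(1)},\qquad \mu_0=R^{-S+o(1)}.$$
The Frostman bounds and conditions 1–3 now give
$$G\le1+\tfrac n2-b,\qquad S\ge s,\qquad D(1)\ge S-1,\qquad D(i)\ge\alpha i. \tag{5.2}$$

**Finding a scale.** Since $D(0)=0$ and $D(1)>\alpha$, there are a rational $t\in(0,1)$ and $\theta>0$ such that
$$D(t)\le\alpha t+\tau/2,\qquad D(i)\ge\alpha i+\theta\quad(t\le i\le1). \tag{5.3}$$
Indeed, take $t$ slightly beyond the last zero of $D(i)-\alpha i$. Put
$$c_i=(i;(1-2i)_+,1-i,1),\qquad \Phi(i)=H(c_i)-2D(i)+ni.$$
Proposition 5(b), (5.2) and (5.3) give
$$\Phi(t)\ge b-\tfrac32\tau,\qquad \Phi(1)\le d+1-s<b-2\tau.$$
Fix a rational $h>0$, small in terms of $t,\theta,\tau$. There is then a rational $i\in[t,1-3h]$ with
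$$\Phi(i+h)<b-\tfrac32\tau\le\Phi(i). \tag{5.4}$$

Set $k=(1-2i+2h)_+$. For $0\le m\le n$, let $\mathbf i^m$ have its first $m$ entries equal to $i+h$ and the others equal to $i$. Put
$$w_m=(\mathbf i^m;k,\mathbf1-\mathbf i^m,1)\in\mathcal D_2.$$
Clearly $H(w_0)\ge H(c_i)$. We claim that $H(w_n)=H(c_{i+h})$.

Suppose otherwise, so that $k>0$. Take a generic $j\in(1-5h,1-4h)$. For $(1-2i-2h)_+<k'<k$, the point $c(k',j)$ lies below $(i+h;k',1-i-h,1)$ and within $O(h)$ of $c_{i+h}$. By (3.4), $K>0$ at a set of these points of positive measure. Proposition 5(a) gives $\Phi(i+h)\ge b-O(h)$, contradicting (5.4).

By (3.4), the increments $H_2(w_{m-1}\vee w_m)-H_2(w_{m-1})$ sum to at least $D(i+h)-D(i)$. Consequently,
$$\sum_{m=1}^n\big[2H_2(w_{m-1}\vee w_m)-H_2(w_{m-1})-H_2(w_m)\big]\ge\Phi(i)-\Phi(i+h)+nh>nh.$$
Fix $m$ for which the bracket exceeds $h$.

**The planar configurations.** Obtain $w$ from $w_{m-1}$ by decreasing $l_m$ and $j$ by $h$, and increasing each $i_{m'}$, $m'\ne m$, by a sufficiently small rational $h'\in(0,h)$. Put $\Delta=R^{-h}$.

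For each $w$-cell $Z$, let $\nu_Z,\mu_Z$ be the unnormalized marginals of $\pi|_Z$. Use the coordinates of (3.3), together with $\zeta=R^{1-h}(y_d-q(x))$. For $\nu_Z\times\mu_Z$-almost every pair,
$$R^{1-h}(p(x)-y_d)=\Gamma+B\xi-\zeta+O(\Delta R^{-h'}). \tag{5.5}$$

Partition $Z$ into parts $P$ according to the $\Delta$-square of $(B,\Gamma)$, and into parts $Y$ according to the $\Delta$-square of $(\xi,\zeta)$. Again use the centres of $U$ and $V$. Call a non-null intersection $P\cap Y$ an *edge*.

Uniformize once more, so that the parts $P$, the parts $Y$, the edges, and the parts indexed by $(Z,U)$ and $(Z,V)$ have respective masses
$$m_P,\quad m_Y,\quad m_E,\quad m_U,\quad m_V,$$
up to logarithmic factors. The exponents of the first three are, up to $O(h')+o(1)$, the values of $H_2$ at $w_{m-1}$, $w_m$ and $w_{m-1}\vee w_m$. Thus, for a fixed $\gamma>0$,
$$m_E^2\le R^{-\gamma}\Delta\,m_Pm_Y. \tag{5.6}$$

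Each $P$ involves $\lessapprox m_P/m_U$ cubes $U$, and each $Y$ involves $\lessapprox m_Y/m_V$ cubes $V$. Condition 1 gives
$$m_E\lessapprox\delta^{-1-\varepsilon}\nu_0\mu_0\frac{m_Pm_Y}{m_Um_V}.$$
Also $\nu_Z\lessapprox(m_U/\nu_0)\nu$ and $\mu_Z\lessapprox(m_V/\mu_0)\mu$. The products $\nu_Z\times\mu_Z$ live on disjoint sets, since each cell is a product set. Therefore
$$\varrho:=\frac{m_E}{m_Pm_Y}\sum_Z\nu_Z\times\mu_Z\lessapprox\delta^{-1-\varepsilon}\nu\times\mu. \tag{5.7}$$

**The new coupling.** Choose $\pi'$ of largest mass subject to
$$\pi'\le\frac\delta{\delta'}\mathbf1_{\{|p(x)-y_d|\le\delta'\}}\,\varrho, \tag{5.8}$$
with the marginals of each $\pi'|_Z$ dominated by $\nu_Z,\mu_Z$. A maximizer exists by weak compactness of the densities. We show that $\|\pi'\|\gtrapprox1$.

Suppose $\|\pi'\|\le1/10$. Restrict $\nu_Z,\mu_Z$ to the sets where the marginal constraints are not saturated, obtaining $\nu_Z',\mu_Z'$. On the product of these sets, maximality forces equality in (5.8).

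The total mass removed on either side is at most $1/10$. So edges of total mass at least $3/5$ have both their $P$ and their $Y$ retaining half their marginal mass. There are $\gtrapprox1/m_E$ such edges.

Let $\mathcal I(\omega)$ be the sum over $Z$ of the quantities in Lemma 6 for $\nu_Z',\mu_Z'$. For a large dyadic constant $C$, (5.5) and (5.6) give
$$\mathcal I(C\Delta)\gtrapprox\frac{m_Pm_Y}{\Delta m_E}\ge R^{\gamma/2}\Delta^{-3/2}(m_Pm_Y)^{1/2}.$$
Put $\omega=\Delta\delta'/(2\delta)$. Summing Lemma 6 over $Z$ and over dyadic scales gives
$$|\mathcal I(\omega)-\mathcal I(C\Delta)|\lessapprox R^{3\varepsilon/2}\Delta^{-3/2}(m_Pm_Y)^{1/2}.$$
This error is negligible, since $\varepsilon\to0$ while $\gamma$ is fixed. Likewise $\varepsilon<h'/2$ eventually, so (5.5) shows that every pair counted by $\mathcal I(\omega)$ is $\delta'$-incident. Hence
$$\|\pi'\|\ge\frac\delta{\delta'}\frac{m_E}{m_Pm_Y}\,\omega\,\mathcal I(\omega)\gtrapprox1.$$

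**Verification of the conditions.** Condition 1 follows from (5.7) and (5.8). The marginal constraints give condition 2, and also condition 3 for cubes of side at least $R^{-i}$.

Let $Q$ have side $R^{-r}$, where $i\le r\le1$. For fixed $p$, only $R^{O(h)}$ parts $Y$ contribute to (5.8) over $Q$. Each $Y\cap\{x\in Q\}$ is covered by $R^{O(h)}$ cells of scale $(r;(1-2i)_+,1-i,1)$. By (3.4), its $\pi$-mass is at most
$$R^{-H(c_i)-D(r)+D(i)+O(h)}.$$
Moreover,
$$\frac{m_E}{m_Pm_Y}=R^{H(c_i)+O(h)},\qquad \frac{m_U}{\nu_0}=R^{-D(i)+O(h)}.$$
By (5.8) and (5.3), the $p$-marginal of $\pi'|_{\{x\in Q\}}$ is therefore at most
$$R^{-D(r)+O(h)}\nu\le R^{-\alpha r-\theta/2}\nu.$$
The case $r=1$ also covers sides between $\delta'$ and $\delta$, since $\varepsilon\to0$.

Normalizing $\pi'$ gives a $(\delta',\varepsilon)$-coupling, a contradiction. ∎

## 6. Proof of Theorem 1

Suppose the theorem fails. Choose $s<\dim E$, $b<\dim\mathcal B(E)$ and $\tau$ satisfying (5.1). Replace $E$ by a compact subset carrying an $s$-Frostman probability measure $\mu$. This only enlarges $\mathcal B(E)$.

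For compact $E$, the set $\mathcal B(E)$ is a $G_\delta$. Indeed, missing some distance in a given rational interval is an open condition on the pin. So some compact $X\subset\mathcal B(E)$ carries a $b$-Frostman probability measure $\sigma$. After restricting to small separated pieces and applying a similarity, we may assume
$$E\subset[0,1)^d,\qquad X\subset[0,1]^d-(0,\dots,0,100d).$$

We construct an initial coupling by a standard $L^2$ estimate of the type in [PS]. For a ball $V$ of radius $O(r)$, put
$$F_\lambda(v)=\int_Ve^{\mathrm i\lambda|v-y|^2}\,d\mu(y).$$
The spectrum of $|F_\lambda|^2$ lies in a ball of radius $O(|\lambda|r)$. Its integral over any unit ball is $O(|\lambda|^{-s}\mu(V))$, as one sees by expanding the square against a band-limited majorant.

For $|\lambda|r\ge1$, smoothing $\sigma$ at scale $(|\lambda|r)^{-1}$ therefore gives
$$\int|F_\lambda|^2\,d\sigma\lesssim(|\lambda|r)^{d-b}|\lambda|^{-s}\mu(V).$$
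For smaller $\lambda$, use $|F_\lambda|^2\lesssim r^s\mu(V)$. Since $b+s>d+1$, we obtain
$$\int_{\mathbb R}\int|F_\lambda|^2\,d\sigma\,d\lambda\lesssim r^{s-1}\mu(V). \tag{6.1}$$

Partition $[50d,200d]$ into intervals $T$ of length $\delta/2$, where $\delta$ is dyadic. For a dyadic cube $Q\subset[0,1)^n$ of side $r\ge\delta$, let
$$m(v,T,Q)=\mu\{y:x\in Q,\ |v-y|\in T\}.$$
Two points in this set are $O(r)$ apart. Cover $E$ by boundedly overlapping balls of radius $O(r)$, and majorize the condition on their squared distances by a smooth bump of width $O(\delta)$. Fourier inversion and (6.1) give
$$\sum_{Q\text{ of side }r}\ \sum_T\int m(v,T,Q)^2\,d\sigma(v)\lesssim\delta r^{s-1}.$$

Discard $(v,y)$ if $m(v,T,Q)>C\delta r^\alpha$ for some such $Q\ni x$, where $T\ni|v-y|$. Since $\alpha<s-1$, Markov's inequality is summable over dyadic $r$. For large $C$, independent of $\delta$, at least half of $\sigma\times\mu$ remains.

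For every $v\in X$ and every $T$, some sphere centred at $v$ with radius in $T$ misses $E$. The same radius works for nearby centres. By compactness, we can choose these spheres $p(v,T)$ measurably, all at distance at least some $\eta_\delta>0$ from $E$.

Let $\nu$ be the law of $p(v,T)$, where $v$ has law $\sigma$ and $T$ is uniform. It is $b$-Frostman, with constant independent of $\delta$.

Push the retained part of $\sigma\times\mu$ forward by
$$(v,y)\longmapsto(p(v,T),y),\qquad T\ni|v-y|,$$
and normalize. The result lives on $\{|p(x)-y_d|\le\delta\}$. It satisfies conditions 1–3 with a constant in place of $\delta^{-\varepsilon}$. For small $\delta$, it is thus a $(\delta,\varepsilon)$-coupling to which Proposition 7 applies.

Fix this $\delta$ and this $\nu$. Iterating Proposition 7 gives couplings of the same measures at arbitrarily small scales. Spheres in the support of $\nu$ therefore come arbitrarily close to $E$. This contradicts $\eta_\delta>0$.

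Hence $\dim\mathcal B(E)\le d+1-\dim E$. This is less than $\dim E$, so $E\not\subset\mathcal B(E)$. ∎

## References

[BFOP] T. Borges, B. Foster, Y. Ou, E. Palsson, *Nonempty interior of pinned distance and tree sets*, arXiv:2503.15709.

[BIY] W. Burstein, A. Iosevich, A. Yavicoli, *Falconer's conjecture through descent and chaining*, arXiv:2611.14867.

[CF] *Falconer estimate for circular and cinematic Furstenberg problem*, arXiv:2610.35213.

[CPZ] A. Cohen, C. Pohoata, D. Zakharov, *Lower bounds for incidences*, arXiv:2409.07658.

[FLO] K. Fässler, J. Liu, T. Orponen, *On the Hausdorff dimension of circular Furstenberg sets*, Discrete Analysis (2024).

[GPPP] A. Greenleaf, E. Palsson, M.-Q. Pham, G. Psaromiligkos, *Pinned configuration sets and slicing theorems via Fourier integral operators*, arXiv:2610.32088.

[GSW] L. Guth, N. Solomon, H. Wang, *Incidence estimates for well spaced tubes*, Geom. Funct. Anal. 29 (2019).

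[Hu] J.-J. Huang, *The density of rational points near hypersurfaces*, Duke Math. J. 169 (2020).

[IS] A. Iosevich, S. Senger, *Sharpness of Falconer's $(d+1)/2$ estimate*, Ann. Acad. Sci. Fenn. Math. 41 (2016).

[KS] T. Keleti, P. Shmerkin, *New bounds on the dimensions of planar distance sets*, Geom. Funct. Anal. 29 (2019).

[MS] P. Mattila, P. Sjölin, *Regularity of distance measures and sets*, Math. Nachr. 204 (1999).

[PR] M. Pramanik, K. S. Senthil Raani, *Distances in sparse sets of large Hausdorff dimension*, arXiv preprint (2023).

[PS] Y. Peres, W. Schlag, *Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions*, Duke Math. J. 102 (2000).

[RW] K. Ren, H. Wang, *Furstenberg sets estimate in the plane*, arXiv:2308.08819.
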